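\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\X}{{\rm X}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rr}{\mathfrak r}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\test}{{\sf Test}}
\newcommand{\testv}{{\rm TestV}}
\newcommand{\W}{W^{1,2}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\bR}{\mathbf R}
\newcommand{\sA}{{\sf A}}
\newcommand{\weak}{\rightharpoonup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
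\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We define the mean curvature vector of an individual hypersurface in an $\RCD(K,N)$ space through the first variation of area, although covariant derivatives have no trace on hypersurfaces. We prove that the first variation of any thickening with bounded Willmore energy has a limit which does not depend on the thickening. The only possible exception is the part of the hypersurface charged by the Ricci measure, where uniqueness can really fail. This extends the notion of Gigli and Violo, which concerns almost every level set of a function. We give two applications: a first variation formula for every local minimizer of the perimeter, and the existence of a Brakke flow starting from every bounded set of finite perimeter, obtained as a limit of the Allen--Cahn equation. The main tool is a Bochner estimate for a nonlinear single layer potential, which takes the place of the monotonicity formula.
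\end{abstract}

\title[Mean curvature and Brakke flow in metric spaces]{Mean curvature of individual hypersurfaces\\ and Brakke flow in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Our aim is to give a meaning to the first variation of area of a single hypersurface in an $\RCD(K,N)$ space $(\X,\sfd,\mm)$, and to use it to study minimizers of the perimeter and motion by mean curvature.

In a Riemannian manifold, the mean curvature vector of a hypersurface $\Sigma$ with unit normal $\nu$ is characterized by
\begin{equation}\label{eq:classical}
\int_\Sigma \div v-\nabla v(\nu,\nu)=\int_\Sigma\la H,v\ra\qquad\text{for all vector fields }v.
\end{equation}
In an $\RCD$ space the right-hand side makes sense, because test vector fields have traces \cite{DGP,BPS}. The left-hand side does not: $\nabla v$ is only an $L^2$ tensor, and $\Sigma$ is negligible. Gigli and Violo \cite{GV} overcame this by averaging \eqref{eq:classical} over the level sets of a Sobolev function. They obtain a mean curvature for almost every level set, and they name this restriction as the main limitation of their theory. It leaves out a given minimal boundary, as well as the evolution of a given initial set.

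We show that the left-hand side of \eqref{eq:classical} can be computed for a single hypersurface, by thickening it and letting the thickness go to zero. We allow very general thickenings. Below, $\testv_c(\Omega)$ denotes the test vector fields compactly supported in an open set $\Omega\subset\X$, and $|S|$ is the Hilbert--Schmidt norm.

\begin{definition}\label{def:main}
A \emph{diffuse varifold} in $\Omega$ is a triple $V=(\rho,S,H)$, where $\rho\in L^2_\loc(\Omega)$, $S$ is a non-negative symmetric $2$-tensor with $|S|\le\rho$, and $H$ is a vector field with $|H|^2\rho\in L^1_\loc(\Omega)$, such that
\[
\delta V(v):=\int\rho\div v-S:\nabla v\,\d\mm=\int\la H,v\ra\rho\,\d\mm\qquad\forall v\in\testv_c(\Omega).
\]
A sequence $(V_k)$ is \emph{bounded} if $\sup_k\int_C(1+|H_k|^2)\rho_k\,\d\mm<\infty$ for every compact $C\subset\Omega$.

Let $\mu$ be a Radon measure in $\Omega$ that vanishes on sets of zero capacity. A vector field $H$, locally in $L^2_\mu(T\X)$, is a \emph{mean curvature of $\mu$} if there is a bounded sequence $(V_k)$ with $\rho_k\mm\weak\mu$ and
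\begin{equation}\label{eq:fv}
\lim_k\int\rho_k\div v-S_k:\nabla v\,\d\mm=\int\la H,v\ra\,\d\mu\qquad\forall v\in\testv_c(\Omega).
\end{equation}
\end{definition}

The model case is $S=\rho\,\nu\otimes\nu$. The definition is useful only if \eqref{eq:fv} does not depend on the sequence. This is far from clear, since different thickenings sample the merely measurable tensor $\nabla v$ on disjoint sets. Our main result says that it is true. In the statement, $\rr$ is a finite measure having the same null sets as the non-negative tensor $\mathbf{Ric}-K\la\cdot,\cdot\ra\mm$, see Section \ref{sec:pre}.

\begin{theorem}[Mean curvature of a measure]\label{thm:main}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space, $N<\infty$, and let $\Omega\subset\X$ be open.
\begin{enumerate}
\item[i)] Let $(V_k)$ be bounded in $\Omega$, with $\rho_k\mm\weak\mu$. Then $\mu$ vanishes on sets of zero capacity and, along a subsequence, \eqref{eq:fv} holds for some $H$. Moreover
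\[
\int\phi|H|^2\d\mu\le\liminf_k\int\phi|H_k|^2\rho_k\,\d\mm\qquad\forall\phi\in\test_c(\Omega),\ \phi\ge0.
\]
\item[ii)] If $\mu\perp\mm$, any two mean curvatures of $\mu$ agree $\mu$-a.e.\ on every $\rr$-negligible set. In particular, if also $\mu\perp\rr$, the mean curvature is unique.
\end{enumerate}
\end{theorem}

\begin{remark}[The Ricci measure cannot be ignored]
Let $\X$ be the double of the flat unit disc, and let $\mu$ be the length measure of the equator, which is charged by $\rr$. Layers of concentric circles in the upper and in the lower disc give two opposite unit mean curvatures. On the other hand, $\rr$ is one fixed finite measure, so it charges at most countably many members of any family of disjoint hypersurfaces.
\end{remark}

\begin{remark}[Consistency]\label{rem:cons}
For almost every level set of a function with finite Willmore energy, our mean curvature exists, is unique, and is the one of \cite{GV}; see Proposition \ref{prop:levels}. If $\X$ is a manifold, then $\rr\ll\mm$. If in addition $\mu$ is rectifiable of codimension one, a mean curvature of $\mu$ is its generalized mean curvature as a varifold, with the sign convention \eqref{eq:classical}. Indeed, up to a subsequence $S_k\mm\weak S\mu$ with $S\ge0$ and $|S|\le1$. A blow-up gives $S\nu=\nu$, hence $S=\nu\otimes\nu$.
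\end{remark}

The first application is the Euler--Lagrange equation of the perimeter. We write $\nu_E$ for the outer unit normal of $E$.

\begin{theorem}[First variation formula]\label{thm:min}
Let $\X$ and $\Omega$ be as above, let $h^-\le h^+$ be continuous in $\Omega$, and let $E$ have locally finite perimeter in $\Omega$. Suppose that
\begin{equation}\label{eq:min}
\Per(E,U)\le\Per(E',U)+\int_{E\setminus E'}h^+\d\mm-\int_{E'\setminus E}h^-\d\mm
\end{equation}
whenever $U$ is open and $E\Delta E'\Subset U\Subset\Omega$. Then $\Per(E,\cdot)$ has a mean curvature in $\Omega$ of the form $h\nu_E$, with $h^-\le h\le h^+$.
\end{theorem}

Thus local minimizers of the perimeter are stationary, and local minimizers of $\Per(E)-\int_Eh$ have mean curvature $h\nu_E$. Sets that are $\Lambda$-minimizing have mean curvature bounded by $\Lambda$; locally, this class contains the isoperimetric sets of non-collapsed spaces \cite{APP}.

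The second application is the existence of mean curvature flow in the sense of Brakke \cite{Br}. We say that a measure has \emph{codimension one} if it is concentrated on a set which is $\sigma$-finite for the codimension-one Hausdorff measure. Such a measure is singular with respect to $\mm$, so Theorem \ref{thm:main}-ii) applies to it. We denote by $n$ the essential dimension of $\X$, and by $\X^*$ the set of full measure where $n$ test gradients are linearly independent (see Section \ref{sec:pre}).

\begin{theorem}[Brakke flow]\label{thm:flow}
Let $\X$ be as above and let $E\subset\X$ be a bounded set of finite perimeter. There are finite measures $(\mu_t)_{t\ge0}$ and sets $(E_t)_{t\ge0}$ with the following properties.
\begin{enumerate}
\item[i)] $E_0=E$, $\mu_0=\Per(E,\cdot)$, $\Per(E_t,\cdot)\le\mu_t$ and $\mm(E_t\Delta E_s)\le\sqrt{2|t-s|}\,\Per(E)$.
\item[ii)] For a.e.\ $t$, the measure $\mu_t$ has codimension one, is $(n-1)$-rectifiable on $\X^*$, and has a mean curvature $H_t$.
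\item[iii)] For all $0\le t_1<t_2$ and all non-negative $\phi\in\test_c(\X)$,
\begin{equation}\label{eq:brakke}
\int\phi\,\d\mu_{t_2}-\int\phi\,\d\mu_{t_1}\le-\int_{t_1}^{t_2}\!\!\int\phi|H_t|^2+\la H_t,\nabla\phi\ra\,\d\mu_t\,\d t .
\end{equation}
\end{enumerate}
The $\mu_t$ are limits of the energy measures of solutions to the Allen--Cahn equation.
\end{theorem}

On a manifold one can take $\X^*=\X$, and by Remark \ref{rem:cons} this is the theorem of Ilmanen \cite{Il}, extended to manifolds by Pisante and Punzo \cite{PP}. Their proofs rest on Huisken's monotonicity formula, which needs local bounds on the sectional curvature. We do not prove that the densities of $\mu_t$ are integers, as Tonegawa \cite{To} did in Euclidean space, nor that $\mu_t$ is rectifiable outside $\X^*$.

\begin{remark}[Comparison with earlier work]
For individual sets, earlier notions give scalar information on the mean curvature, through localization \cite{Ke} or through the Laplacian of the distance function \cite{MS}. See also \cite{Di} for limits of minimal hypersurfaces under lower Ricci bounds. They do not provide an integration by parts formula against vector fields. The formula of \cite{GV} does, but only for almost every level set. In the smooth setting, Deng \cite{De} recently proved an $L^2$ Michael--Simon inequality for hypersurfaces in manifolds with non-negative Ricci curvature and Euclidean volume growth. This is another instance in which codimension one and square integrable mean curvature make up for the lack of sectional bounds; we do not use it.
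\end{remark}

Let us describe the idea of the proof. If $w$ is the single layer potential of a smooth hypersurface, then $\Hess w$ is the sum of a function $\sA$ and of a measure proportional to $\nu\otimes\nu$. The mean curvature can be read off from the jump of $\sA\nu$ across the hypersurface. We show that, for a diffuse varifold, Bochner's inequality bounds $\sA$ in $L^2$ uniformly in the thickness. The first variation then becomes the integral of $\sA:\nabla v$ over the whole space, up to lower order terms and a Ricci term. This integral is stable under weak convergence. Applying Bochner's formula on both sides of a hypersurface goes back to Choi and Wang \cite{CW}, who used Reilly's formula. To close the estimate without any bound on area ratios, we use a nonlinear potential, solving $\lambda w-\Delta w=\rho/(a+w)$.

Section \ref{sec:pre} collects the preliminaries. Section \ref{sec:pot} contains the estimates for the potential. Section \ref{sec:H} proves Theorem \ref{thm:main} and a criterion for codimension one. Section \ref{sec:AC} studies the Allen--Cahn equation, and Section \ref{sec:app} proves Theorems \ref{thm:min} and \ref{thm:flow}.

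\section{Preliminaries}\label{sec:pre}

Throughout, $(\X,\sfd,\mm)$ is an $\RCD(K,N)$ space with $N<\infty$ and full support. We may assume $K=-\kappa\le0$. Integrals are taken with respect to $\mm$ unless we say otherwise, and weak convergence of measures is in duality with $C_c$. The space is proper, geodesic and locally doubling, balls have at most exponential volume growth, and the Rellich theorem holds locally. The tangent module has constant dimension $n$ \cite{BS}.

\subsection{Second order calculus}
We use the calculus of \cite{Gi,Sa}. The class $\test(\X)$ consists of the bounded Lipschitz functions $f\in{\sf D}(\Delta)$ with $\Delta f\in\W\cap L^\infty$. We write $\test_c(\Omega)$ for those with compact support in $\Omega$, and $\testv_c(\Omega)$ for the finite sums $\sum g_i\nabla f_i$ with $g_i\in\test_c(\Omega)$ and $f_i\in\test(\X)$. There are cut-off functions in $\test_c$ \cite{AMS}, and $\test_c(\Omega)$ is dense in $C_c(\Omega)$. By truncation and mollified heat flow, a non-negative $w\in{\sf D}(\Delta)$ is the limit in the graph norm of non-negative test functions.

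The heat flow satisfies $|\nabla h_tf|\le e^{\kappa t}h_t|\nabla f|$ \cite{Sa}. For $t\le1$ its kernel is at most $C\mm(B_{\sqrt t}(x))^{-1}e^{-\sfd(x,y)^2/5t}$ \cite{JLZ}.

For $w\in{\sf D}(\Delta)$ we have $\Hess w\in L^2$, depending continuously on $w$. Also $|\nabla w|\in\W$ and $|\nabla w|\nabla|\nabla w|=\Hess w(\nabla w)$. For test functions $g,f$,
\begin{equation}\label{eq:hess}
\int g\Hess w(\nabla f,\nabla f)=-\int\la\nabla w,\nabla f\ra\div(g\nabla f)+g\Hess f(\nabla f,\nabla w).
\end{equation}

Let $\mathbf{Ric}$ be the measure-valued Ricci tensor of \cite[Section 3.6]{Gi}, and put $\bR(v,v'):=\mathbf{Ric}(v,v')+\kappa\la v,v'\ra\mm$. This is a continuous, symmetric, non-negative bilinear map on the separable space $H^{1,2}_{\rm H}(T\X)$, which contains the test fields and the gradients of functions in ${\sf D}(\Delta)$. It satisfies $\bR(gv,v')=g\bR(v,v')$ for $g\in\test(\X)$, and
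\begin{equation}\label{eq:bochner}
\int\Delta w\div v-\Hess w:\nabla v=\bR(\nabla w,v)(\X)-\kappa\int\la\nabla w,v\ra .
\end{equation}
We set $\rr:=\sum_jc_j\bR(v_j,v_j)$, where $(v_j)$ is dense in $H^{1,2}_{\rm H}(T\X)$ and the $c_j>0$ make the sum finite. By continuity, $\bR(v,v)\ll\rr$ for every $v$.

\subsection{Traces and functions of bounded variation}
Capacity means $\W$-capacity. Sobolev functions are identified with their quasi-continuous representatives, and convergence in $\W$ implies convergence quasi-everywhere along a subsequence. For $v\in H^{1,2}_{\rm H}(T\X)$ we have $|v|\in\W$ and $|\nabla|v||\le|\nabla v|$. If $\mu$ vanishes on sets of zero capacity, the traces of test fields are dense in a Hilbert module $L^2_\mu(T\X)$. See \cite{DGP,BPS} for these facts.

We fix a countable family of test functions, dense in ${\sf D}(\Delta)$. For $f_1,\dots,f_n$ in this family, the least eigenvalue $\gamma$ of the matrix $\la\nabla f_i,\nabla f_j\ra$ lies in $\W\cap L^\infty$. We let $\X^*$ be the union of all the sets $\{\gamma>0\}$. It has full $\mm$-measure.

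Let $\mathcal H^h$ be the codimension-one Hausdorff measure, built from the gauge $\mm(B_r)/r$. We use the following facts from \cite{Am,AMP}.
\begin{itemize}
\item Sets that are $\sigma$-finite for $\mathcal H^h$ are $\mm$-negligible.
\item For a Radon measure $\mu$, the set where $\limsup_{r\to0}r\mu(B_r(x))/\mm(B_r(x))>0$ is $\sigma$-finite for $\mathcal H^h$.
\item Perimeter measures have codimension one.
\item If $z\in BV_\loc$, the restriction of $|Dz|$ to a set that is $\sigma$-finite for $\mathcal H^h$ is absolutely continuous with respect to a countable sum of perimeter measures.
\end{itemize}
By \cite{BPS,BPS2}, perimeter measures are $(n-1)$-rectifiable and vanish on sets of zero capacity. Moreover $\int_E\div v=\int\la v,\nu_E\ra\,\d\Per(E,\cdot)$ for test fields $v$, where $\nu_E$ is a unit field.

\section{The single layer potential of a diffuse varifold}\label{sec:pot}

Let $V=(\rho,S,H)$ be a diffuse varifold in $\Omega$, and put $T:=\rho\,{\rm Id}-S$. Then $0\le T\le\rho\,{\rm Id}$ and $\delta V(v)=\int T:\nabla v$. Since $T\in L^2_\loc$, the identity in Definition \ref{def:main} extends by approximation to the fields $\eta v$ with $\eta\in\W_\loc\cap L^\infty$ and $v\in\testv_c(\Omega)$.

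This allows us to localize. For $\phi\in\test_c(\Omega)$ with $0\le\phi\le1$, the pair $(\phi^2\rho,\phi^2S)$ defines a compactly supported diffuse varifold $\phi^2V$ in $\X$, with mean curvature $H-2T\nabla\phi/(\phi\rho)$. If $(V_k)$ is bounded, so is $(\phi^2V_k)$. In the rest of this section all varifolds are compactly supported in $\X$.

\subsection{The main estimate}

\begin{prop}\label{prop:key}
Let $M:=\int\rho$, $B:=\int|H|^2\rho$, $\lambda\ge1+\kappa$ and $a>0$. There is a non-negative $w\in{\sf D}(\Delta)$ solving
\begin{equation}\label{eq:pot}
\lambda w-\Delta w=\rho/\bar w,\qquad\bar w:=a+w.
\end{equation}
Set $Y:=\nabla w/\bar w$, $\sA:=\Hess w+S/\bar w$ and $D:=\int|\nabla w|^2+\lambda w^2$. Then $D=\int\rho w/\bar w\le M$. Moreover, with an absolute constant $C$,
\begin{equation}\label{eq:key}
\int\Big(\rho|Y|^2+|\sA|^2+\frac{|\nabla w|^4+\rho^2-|S|^2}{\bar w^2}\Big)+\bR(\nabla w,\nabla w)(\X)\le C(B+\lambda M),
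\end{equation}
and for every $v\in\testv_c(\X)$
\begin{equation}\label{eq:rep}
\Big|\delta V(v)+a\int\sA:\nabla v+(\lambda-\kappa)\la\nabla w,v\ra\Big|\le C\sqrt{B+\lambda M}\,\Big(\|v\|_\infty\sqrt D+a\sqrt{\bR(v,v)(\X)}\Big).
\end{equation}
\end{prop}

\begin{proof}
Minimize $\int\frac12(|\nabla w|^2+\lambda w^2)-\rho\,\ell(w)$ in $\W(\X)$, where $\ell(s)=\log(1+s/a)$ for $s\ge0$ and $\ell(s)=s/a$ for $s<0$. The functional is convex and coercive. The minimizer solves $\lambda w-\Delta w=\rho\ell'(w)$, whose right-hand side is non-negative and in $L^2$. Hence $w\ge0$ and \eqref{eq:pot} holds. Testing with $w$ gives the formula for $D$.

We write $\tilde\rho:=\rho/\bar w$, $\tilde S:=S/\bar w$, $Q:=\nabla w\otimes\nabla w/\bar w$ and $y^2:=\int\rho|Y|^2=\int\tilde\rho|Q|$. Take non-negative test functions $w_j\to w$ in the graph norm, and define $\bar w_j,Y_j,Q_j$ in the same way.

\textbf{Step 1}: \emph{the $L^4$ bound.} As in \cite{LV}, an integration by parts gives
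\[
\int|Q_j|^2=\int2\Hess w_j:Q_j+|Q_j|\Delta w_j .
\]
Thus $Q_j$ is bounded in $L^2$. It converges to $Q$ in measure, so $Q_j\weak Q$ and $|Q_j|\weak|Q|$ in $L^2$. In the limit, $\int|Q|^2-|Q|\Delta w\le2\int\Hess w:Q$. Now use \eqref{eq:pot}, together with $\tilde S:Q\ge0$ and $\lambda\int w|Q|\le\lambda M$. We get
\begin{equation}\label{eq:s1}
y^2+\|Q\|_2^2\le2\|\sA\|_2\|Q\|_2+\lambda M .
\end{equation}

\textbf{Step 2}: \emph{first variation and Bochner's inequality.} The field $-Y_j$ is the gradient of the test function $-\log(1+w_j/a)$. Therefore
\[
\int\frac{S:\Hess w_j-\rho\Delta w_j}{\bar w_j}+T(Y_j,Y_j)=-\int\la H,Y_j\ra\rho\le\sqrt B\Big(\int\frac{\rho|Q_j|}{\bar w_j}\Big)^{1/2}.
\]
We drop the term $T(Y_j,Y_j)\ge0$. Since $\rho/\bar w_j\to\tilde\rho$ and $S/\bar w_j\to\tilde S$ in $L^2$, we obtain
\[
\int\tilde S:\Hess w-\tilde\rho\Delta w\le\sqrt B\,y .
\]
Because $\tilde\rho+\Delta w=\lambda w$, we have the pointwise identity
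\[
2(\tilde S:\Hess w-\tilde\rho\Delta w)=|\sA|^2+(\tilde\rho^2-|\tilde S|^2)+\big((\Delta w)^2-|\Hess w|^2\big)-\lambda^2w^2 .
\]
Integrate it, and use \eqref{eq:bochner} with $v=\nabla w$ and the bound $\int\kappa|\nabla w|^2+\lambda^2w^2\le\lambda M$. The result is
\begin{equation}\label{eq:s2}
\int\big(|\sA|^2+\tilde\rho^2-|\tilde S|^2\big)+\bR(\nabla w,\nabla w)(\X)\le2\sqrt B\,y+\lambda M .
\end{equation}
Here $\tilde\rho^2-|\tilde S|^2\ge0$. By \eqref{eq:s1} and \eqref{eq:s2}, $y^2\le\|\sA\|_2^2+\lambda M\le2\sqrt By+2\lambda M$. Hence $y^2\le4(B+\lambda M)$. Inserting this in \eqref{eq:s2}, and then in \eqref{eq:s1}, proves \eqref{eq:key}.

\textbf{Step 3}: \emph{proof of \eqref{eq:rep}.} Test \eqref{eq:pot} with $|\nabla w|$. Since $S\ge0$, we have $\la\nabla|\nabla w|,\nabla w\ra\le|\sA||\nabla w|$, and so
\begin{equation}\label{eq:s3}
\int\rho|Y|\le(\|\sA\|_2+\lambda\|w\|_2)\|\nabla w\|_2\le C\sqrt{B+\lambda M}\sqrt D .
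\end{equation}
Next we use $v/\bar w$ as a test field. By \eqref{eq:pot} and \eqref{eq:bochner},
\begin{align*}
\int\frac{\la H,v\ra\rho+T(Y,v)}{\bar w}&=\int\tilde\rho\div v-\tilde S:\nabla v=\int(\lambda w-\Delta w)\div v+(\Hess w-\sA):\nabla v\\
&=-\int\big(\sA:\nabla v+(\lambda-\kappa)\la\nabla w,v\ra\big)-\bR(\nabla w,v)(\X).
\end{align*}
Multiply by $a$, and note that $a/\bar w=1-w/\bar w\le1$. There are three error terms. The first is $|\int\la H,v\ra\rho w/\bar w|\le\|v\|_\infty\sqrt{BD}$. The second is at most $\|v\|_\infty\int\rho|Y|$, which is bounded by \eqref{eq:s3}. The third is $a|\bR(\nabla w,v)(\X)|$, which is bounded by the Cauchy--Schwarz inequality and \eqref{eq:key}.
\end{proof}

\subsection{Compactness}

\begin{lemma}\label{lem:cpt}
Let $(V_k)$ be a bounded sequence, supported in a fixed compact set, with $\rho_k\mm\weak\mu$.
\begin{enumerate}
\item[i)] For every $\tau>0$ there is $C_\tau$ such that, for all $k$ and all $\psi\in\W\cap L^\infty$,
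\begin{equation}\label{eq:ei}
\int|\psi|\rho_k\le\tau\|\psi\|_\infty+C_\tau\|\psi\|_{\W}.
\end{equation}
In particular $\mu$ vanishes on sets of zero capacity.
\item[ii)] Suppose that $|\sigma_k|\le L\rho_k$ and $\sigma_k\mm\weak\sigma$. If $\psi_k\to\psi$ in $\W$ and $\sup_k\|\psi_k\|_\infty<\infty$, then $\int\psi_k\sigma_k\to\int\psi\,\d\sigma$.
\item[iii)] For fixed $\lambda$ and $a$, the potentials $w_k$ converge in $\W(\X)$ to the unique non-negative $w\in\W(\X)$ such that
\begin{equation}\label{eq:lim}
\int\la\nabla w,\nabla\psi\ra+\lambda w\psi=\int\frac{\psi}{a+w}\,\d\mu\qquad\forall\psi\in\W\cap L^\infty .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ bound the masses. We first show that $(w_k)$ is precompact in $\W$ for any fixed $\lambda$ and $a$. Let $\zeta$ be the distance from the common support, divided by $R$ and truncated at $1$. Testing \eqref{eq:pot} with $\zeta^2w_k$ gives $\lambda\int\zeta^2w_k^2\le\int|\nabla\zeta|^2w_k^2\le M/R^2$. By the Rellich theorem, $(w_k)$ is precompact in $L^2(\X)$.

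Consider a subsequence that converges in $L^2$. As in \cite{BM}, we subtract the equations for $w_k$ and $w_l$ and test with $w_k-w_l$ truncated at height $\tau$. With $Z:=\{|w_k-w_l|\ge\tau\}$, this gives
\[
\int_{\X\setminus Z}|\nabla(w_k-w_l)|^2\le2\tau M/a .
\]
On $Z$ we use \eqref{eq:key}, which gives $\int_Z|\nabla w_k|^2\le C\|\bar w_k\|_{L^2(Z)}$, and likewise for $w_l$. This tends to $0$ as $k,l\to\infty$, because $\mm(Z)\to0$ and the $w_k^2$ are uniformly integrable. So the subsequence is Cauchy in $\W$.

i) Take $a=1$, $\lambda=1+\kappa$ and $s\ge1$. On $\{w_k>2s\}$ we have $\bar w_k\le3(w_k-s)$. Hence
\[
\int_{\{w_k>2s\}}\rho_k\le3\int\frac{\rho_k(w_k-s)^+}{\bar w_k}\le3\int_{\{w_k>s\}}|\nabla w_k|^2+\lambda w_k^2 .
\]
By precompactness this is at most $\tau$ for all $k$, provided $s$ is large. On the complement,
\[
\int_{\{w_k\le2s\}}|\psi|\rho_k\le(1+2s)\int\frac{|\psi|\rho_k}{\bar w_k}\le(1+2s)\sqrt{\lambda M}\,\|\psi\|_{\W}.
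\]
This proves \eqref{eq:ei}. For Lipschitz $\psi$ the inequality passes to $\mu$. Therefore $\mu$ vanishes on compact sets of zero capacity, and by inner regularity on all Borel ones.

ii) This is clear if $\psi_k=\psi$ is Lipschitz. In general, approximate $\psi$ in $\W$ and quasi-everywhere by uniformly bounded Lipschitz functions, and use \eqref{eq:ei}.

iii) By ii), every limit point of $(w_k)$ solves \eqref{eq:lim}. Given two solutions, subtract the equations and test with their truncated difference. Since $s\mapsto1/(a+s)$ is decreasing, the solutions coincide.
\end{proof}

\section{The mean curvature of a measure}\label{sec:H}

\subsection{Existence and uniqueness}
By separability there is a countable set $\mathcal D\subset\testv_c(\Omega)$ with the following property. Every $v\in\testv_c(\Omega)$ is the limit in $H^{1,2}_{\rm H}$ of a uniformly bounded sequence $(v_j)\subset\mathcal D$, supported in a fixed compact subset of $\Omega$. In particular $|v-v_j|\to0$ in $\W$. It follows that a mean curvature $H$ is determined by the numbers $\int\la H,v\ra\d\mu$ with $v\in\mathcal D$.

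\begin{proof}[Proof of Theorem \ref{thm:main}]
i) We apply Lemma \ref{lem:cpt} to the sequences $(\phi^2V_k)$. It shows that $\mu$ vanishes on sets of zero capacity, and that $\int|v|^2\rho_k\to\int|v|^2\d\mu$ for $v\in\testv_c(\Omega)$. Pass to a subsequence along which $\delta V_k(v)$ converges for all $v\in\mathcal D$.

For fields supported in a compact set we have $|\delta V_k(v)|^2\le C\int|v|^2\rho_k$. By \eqref{eq:ei}, $\delta V_k(v)$ then converges for every $v\in\testv_c(\Omega)$, and the limit is locally bounded for the norm of $L^2_\mu(T\X)$. The Riesz theorem gives $H$. For the last claim, pass to the limit in
\[
2\delta V_k(\phi v)-\int\phi|v|^2\rho_k\le\int\phi|H_k|^2\rho_k
\]
and take the supremum over $v$.

ii) Let $(V_k)$ and $(V'_k)$ produce the mean curvatures $H$ and $H'$. Let $C\subset\Omega$ be compact with $\rr(C)=0$. After multiplying by $\phi^2$, with $\phi=1$ near $C$, we may assume that both sequences are supported in a fixed compact set. Fix $\lambda=1+\kappa$ and $a>0$, and let $w_k,\sA_k,D_k$ and $w'_k,\sA'_k,D'_k$ be as in Proposition \ref{prop:key}. By Lemma \ref{lem:cpt}-iii), $w_k$ and $w_k'$ have the same limit in $\W$. By \eqref{eq:key} we may assume $\sA_k\weak\sA$ and $\sA_k'\weak\sA'$ in $L^2$.

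We claim that $\sA=\sA'$. Let $g\in\test_c(\X)$ and $f\in\test(\X)$. By \eqref{eq:hess}, $\int g\Hess(w_k-w'_k)(\nabla f,\nabla f)\to0$. Since $|\sA_k-\Hess w_k|\le\rho_k/a$, and likewise for $\sA'_k$, we obtain
\[
\Big|\int g\,(\sA-\sA')(\nabla f,\nabla f)\Big|\le\frac{2\Lip(f)^2}a\int|g|\,\d\mu .
\]
So the measure $(\sA-\sA')(\nabla f,\nabla f)\,\mm$ is absolutely continuous with respect to $\mu$. As $\mu\perp\mm$, it vanishes. The claim follows by polarization.

Next, $w_k/\bar w_k$ takes values in $[0,1]$ and has $\W$-norm at most $\sqrt M/a$, where $M$ bounds the masses. By \eqref{eq:ei}, $D_k\le\tau+C_\tau\sqrt M/a$ for every $\tau>0$, and likewise for $D'_k$. Thus $D_k+D_k'\le\omega(a)$, where $\omega(a)\to0$ as $a\to\infty$.

Now subtract the inequalities \eqref{eq:rep} for $V_k$ and $V_k'$, and let $k\to\infty$. The integrals involving $\sA$ and $\nabla w$ cancel, and we are left with
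\[
\Big|\int\la H-H',v\ra\,\d\mu\Big|\le C_0\Big(\|v\|_\infty\sqrt{\omega(a)}+a\sqrt{\bR(v,v)(\X)}\Big),
\]
with $C_0$ independent of $a$ and $v$. Apply this to $\eta_jv$, where $\eta_j\in\test_c(\Omega)$, $0\le\eta_j\le1$ and $\eta_j\to\chi_C$ pointwise, with supports shrinking to $C$. We have
\[
\bR(\eta_jv,\eta_jv)(\X)=\int\eta_j^2\,\d\bR(v,v)\to\bR(v,v)(C)=0 .
\]
Letting first $j\to\infty$ and then $a\to\infty$ gives $\int_C\la H-H',v\ra\,\d\mu=0$ for all test fields $v$. Hence $H=H'$ $\mu$-a.e.\ on $C$, and we conclude by inner regularity.
\end{proof}

\subsection{Level sets}
Let $u\in\W(\X)$ have finite Willmore energy in the sense of \cite{GV}. Write $P_s:=\Per(\{u<s\},\cdot)$ and $e_u:=\nabla u/|\nabla u|$. By \cite[Theorem 1.1]{GV} there is a field $\vec H(u)\in L^2(|\nabla u|\mm)$ such that, for every test field $v$ and a.e.\ $s$,
\[
\int\div v-\nabla v(e_u,e_u)\,\d P_s=\int\la\vec H(u),v\ra\,\d P_s .
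\]

\begin{prop}\label{prop:levels}
For a.e.\ $s$ the measure $P_s$ has a unique mean curvature $H_s$. For every $v\in\testv_c(\X)$ and a.e.\ $s$ we have $\int\la H_s,v\ra\,\d P_s=\int\la\vec H(u),v\ra\,\d P_s$.
\end{prop}

\begin{proof}
Let $\rho=\tau^{-1}\chi_{\{s<u<s+\tau\}}|\nabla u|$. By the coarea formula, $(\rho,\rho\,e_u\otimes e_u,\vec H(u))$ is a diffuse varifold. By the Lebesgue differentiation theorem, for a.e.\ $s$ these varifolds stay bounded as $\tau\to0$, their weights converge to $P_s$, and their first variations converge to $\int\la\vec H(u),v\ra\,\d P_s$ for all $v$ in any given countable set containing $\mathcal D$. Theorem \ref{thm:main}-i) gives $H_s$ and the formula.

The singular part of $\rr$ is concentrated on an $\mm$-negligible set, which is $P_s$-negligible for a.e.\ $s$ by the coarea formula. Since $P_s\perp\mm$, we get $P_s\perp\rr$ for a.e.\ $s$. Theorem \ref{thm:main}-ii) gives uniqueness.
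\end{proof}

\subsection{A criterion for codimension one}
The next result replaces the density bounds that usually come from the monotonicity formula.

\begin{prop}\label{prop:codim}
Let $(V_k)$ be bounded in $\X$, with $\rho_k\mm\weak\mu$. Suppose that there are $L>0$ and $\psi_k\in\W_\loc$ such that
\[
0\le\psi_k\le L,\qquad|\nabla\psi_k|\le L\rho_k,\qquad\psi_k\to0\text{ in }L^1_\loc,\qquad\psi_k\rho_k\mm\weak\mu'\ge\mu .
\]
Then $\mu$ has codimension one, and its restriction to $\X^*$ is $(n-1)$-rectifiable.
\end{prop}

\begin{proof}
Fix $\phi\in\test_c(\X)$ with $0\le\phi\le1$. Let $w_k$ be the potential of $\phi^2V_k$, and let $w=\lim w_k$.

\textbf{Step 1}: \emph{codimension one.} Test \eqref{eq:pot} with $\phi^2\psi_k/\bar w_k$ and drop the term $-\phi^2\psi_k|Y_k|^2$. This gives
\[
\int\frac{\phi^4\psi_k\rho_k}{\bar w_k^2}\le L\int\phi^2\rho_k|Y_k|+2\|\psi_k\nabla\phi\|_2\|Y_k\|_2+\lambda\int\phi^2\psi_k .
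\]
The last two terms tend to zero. By \eqref{eq:key} and Lemma \ref{lem:cpt}-ii) we get $\int\phi^4\bar w^{-2}\d\mu\le C\sqrt\lambda$, with $C$ independent of $\lambda$ and $a$. Choose $\lambda=r^{-2}$ and $a^2=\tau r$, with $r$ and $\tau$ small. Then
\begin{equation}\label{eq:small}
\int_{\{w\le a\}}\phi^4\,\d\mu\le4C\tau .
\end{equation}

Let $U_r(x):=\int_0^\infty e^{-s/r^2}h_s(\phi^2\mu)(x)\,\d s$. By \eqref{eq:lim}, $w$ is the $\lambda$-resolvent of a measure bounded by $\phi^2\mu/a$. Hence $h_\sigma w\le e^{\lambda\sigma}U_r/a$ everywhere. Letting $\sigma\to0$, we find $w\le U_r/a$ quasi-everywhere. So \eqref{eq:small} also holds for the set $\{U_r\le\tau r\}$.

Let $N_0$ be the set of points $x$ such that $r\mu(B_r(x))/\mm(B_r(x))\to0$ as $r\to0$. Fix $x\in N_0$ and $\theta>0$. The Gaussian bound and the doubling property give $h_s(\phi^2\mu)(x)\le C\theta s^{-1/2}+C_{x,\theta}$ for all $s>0$. Hence $U_r(x)=o(r)$. By Fatou's lemma, $\int_{N_0}\phi^4\d\mu\le4C\tau$. Since $\tau$ and $\phi$ are arbitrary, $\mu(N_0)=0$. Thus $\mu$ has codimension one.

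\textbf{Step 2}: \emph{rectifiability.} Now take $a=1$ and $\lambda=1+\kappa$. Let $f_1,\dots,f_n$ and $\gamma$ be as in the definition of $\X^*$. The functions $z_{i,k}:=\la\nabla w_k,\nabla f_i\ra$ satisfy
\[
|Dz_{i,k}|\le\big(\Lip(f_i)(|\sA_k|+\phi^2\rho_k)+|\Hess f_i||\nabla w_k|\big)\mm .
\]
Therefore their limit $z_i:=\la\nabla w,\nabla f_i\ra$ is in $BV_\loc$.

The tangent module has dimension $n$ and $S_k\ge0$, so $\gamma|S_k|\le\sum_iS_k(\nabla f_i,\nabla f_i)$. By \eqref{eq:key}, $\phi^2(\rho_k-|S_k|)/\bar w_k$ is bounded in $L^2$. Consequently
\[
\gamma\phi^2\rho_k/\bar w_k\le q_k-\sum_i\Hess w_k(\nabla f_i,\nabla f_i),
\]
with $q_k$ bounded in $L^2$. Integrate against a non-negative $g\in\test_c(\X)$, use \eqref{eq:hess}, and let $k\to\infty$. We have $|\int z_i\div(g\nabla f_i)|\le\Lip(f_i)\int g\,\d|Dz_i|$, and we obtain
\[
\frac{\gamma\phi^2}{\bar w}\,\mu\le q\,\mm+\sum_i\Lip(f_i)|Dz_i|\qquad\text{for some }q\in L^1_\loc .
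\]
By Step 1, $\mu$ is concentrated on a set that is $\sigma$-finite for $\mathcal H^h$, and hence $\mm$-negligible. Also $\bar w<\infty$ $\mu$-a.e. So on $\{\gamma\phi>0\}$ the measure $\mu$ is absolutely continuous with respect to a countable sum of perimeter measures, and these are $(n-1)$-rectifiable.
\end{proof}

\section{The Allen--Cahn equation}\label{sec:AC}

For $u\in[0,1]$ let
\[
G(u):=6u(1-u),\qquad F:=\tfrac12G^2,\qquad\Phi(u):=\int_0^uG .
\]
Then $\Phi(1)=1$, $0\le G\le\frac32$, $G''=-12$ and $(G')^2=36-24G$. The energy density is
\[
e=e_\eps(u):=\tfrac\eps2|\nabla u|^2+\tfrac1\eps F(u)\ \ge\ G(u)|\nabla u|=|\nabla\Phi(u)| .
\]
We say that $u_0\in\W(\X)$ is \emph{well prepared} if $0\le u_0\le1$ and $\eps|\nabla u_0|\le G(u_0)$. The following lemma is the usual Modica--Mortola construction.

\begin{lemma}\label{lem:data}
Let $E$ be a bounded set of finite perimeter. There are well prepared $u_0^\eps$ such that $u_0^\eps\to\chi_E$ in $L^1$ and $\int e_\eps(u_0^\eps)\to\Per(E)$.
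\end{lemma}

\begin{proof}
We may assume that $E$ and its complement have positive measure. Fix a small $\tau>0$. By \cite{ADM} there is a Lipschitz $f:\X\to[0,1]$ with bounded support such that $\|f-\chi_E\|_1\le\tau^2$ and $\int{\rm lip}_af\le\Per(E)+\tau$, where ${\rm lip}_a$ is the asymptotic Lipschitz constant. For $s\in(\tau,1-\tau)$ we have $\|\chi_{\{f>s\}}-\chi_E\|_1\le\tau$.

Let $r_s$ be the signed distance from the boundary of $\{f>s\}$, positive inside. Let $q(x):=1/(1+e^{-6x})$, so that $q'=G(q)$ and $\int_{\mathbb R}(q')^2=1$. For small $\eps$, the function $u_s:=q(r_s/\eps)$ is well prepared, and $e_\eps(u_s)\le\eps^{-1}q'(r_s/\eps)^2$.

If $|r_s(x)|<b$, then $s$ lies between the infimum and the supremum of $f$ on $B_b(x)$. Hence
\[
\int_\tau^{1-\tau}\mm(\{|r_s|<b\})\,\d s\le2b\int\Lip(f;B_b(x))\,\d\mm(x).
\]
The last integral tends to $\int{\rm lip}_af$ as $b\to0$, and grows at most exponentially in $b$. The function $q'$ is even, and decreases exponentially on $(0,\infty)$. The layer cake formula therefore gives
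\[
\limsup_{\eps\to0}\int_\tau^{1-\tau}\Big(\int e_\eps(u_s)+\eps^{-1/2}\|u_s-\chi_{\{f>s\}}\|_1\Big)\d s\le\Per(E)+\tau .
\]
Choose $s$ for which the integrand does not exceed its average, and let $\tau\to0$ slowly with $\eps$. This gives convergence in $L^1$ and the upper bound on the energy. The lower bound follows from $e\ge|\nabla\Phi(u)|$.
\end{proof}

We shall use repeatedly that if $\Phi(u_k)\to\chi_E$ in $L^1_\loc$ and $\int e_{\eps_k}(u_k)\to\Per(E)$, then $e_{\eps_k}(u_k)\mm\weak\Per(E,\cdot)$. This follows from the lower semicontinuity of the total variation on open sets.

Let $g$ be a bounded Lipschitz function, and let $u_0$ be well prepared. We consider
\begin{equation}\label{eq:AC}
\partial_tu=\Delta u+\mathcal N,\qquad\mathcal N:=-\eps^{-2}F'(u)+\eps^{-1}gG(u),\qquad u(0)=u_0 .
\end{equation}
Extended by zero for $u\notin[0,1]$, the nonlinearity is Lipschitz in $(x,u)$. Picard iteration gives a global solution, which on bounded time intervals lies in $H^1_tL^2\cap L^2_t{\sf D}(\Delta)$ and has bounded gradient. Testing with $u^-$ and $(u-1)^+$ shows that $0\le u\le1$. Put
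\[
\mathsf f:=\eps\Delta u-\eps^{-1}F'(u)=\eps\partial_tu-gG(u).
\]
By mollification in time, for every bounded Lipschitz $\phi$ the function $t\mapsto\int\phi e$ is absolutely continuous, with
\begin{equation}\label{eq:energy}
\frac{\d}{\d t}\int\phi e=-\int\phi\,\mathsf f\,\partial_tu+\eps\,\partial_tu\la\nabla u,\nabla\phi\ra .
\end{equation}

The next lemma is a version of the gradient bound of Modica \cite{Mo} and Ilmanen \cite{Il}.

\begin{lemma}\label{lem:modica}
Suppose that $\eps^2\kappa+6\eps\|g\|_\infty\le1$, and let $\beta:=\eps^2(\kappa+\Lip g)$. Then $\eps|\nabla u|\le G(u)+\beta$ at all times. Moreover, for a.e.\ $t$,
\[
\rho:=e+\frac{3\beta+\beta^2}{2\eps},\qquad S:=\eps\nabla u\otimes\nabla u,\qquad H\rho:=\mathsf f\,\nabla u
\]
define a diffuse varifold in $\X$, and $|H|^2\rho\le\mathsf f^2/\eps$.
\end{lemma}

\begin{proof}
We work on a bounded time interval. Let $p:=|\nabla u|$ and $b:=(G(u)+\beta)/\eps$. Then $\partial_tb-\Delta b=(G'\mathcal N-G''p^2)/\eps$. For fixed $(x,t)$, define the polynomial
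\[
\Psi(z):=(\kappa+\partial_u\mathcal N)z+\eps^{-1}\big(G\Lip g-G'\mathcal N+G''z^2\big).
\]
Since $F'=GG'$ and $(G')^2-GG''=36-12G\ge18$, we compute
\begin{align*}
\eps^3\Psi(b)&=\eps^2(\kappa+\Lip g)G+\beta\big(\eps^2\kappa+\eps gG'-(G')^2+GG''\big)+\beta^2G''\\
&\le\beta\big(\tfrac32+1-18\big)\le0 .
\end{align*}

Choose a constant $\Lambda$ so large that $\Lambda+\partial_u\mathcal N\ge0$, and that $\Lambda-\kappa$ exceeds the Lipschitz constant of $\Psi$ on the bounded range of $p$ and $b$. Let $\mathcal S_t:=e^{(\kappa-\Lambda)t}h_t$. Duhamel's formula for the operator $\Delta-\Lambda$ and the gradient estimate for $h_t$ give
\[
p(t)\le\mathcal S_tp(0)+\int_0^t\mathcal S_{t-s}\big[(\Lambda+\partial_u\mathcal N)p+\eps^{-1}G\Lip g\big]\d s .
\]
We subtract Duhamel's formula for $b$, written with the semigroup $\mathcal S_t$. As $p(0)\le b(0)$, we obtain
\[
(p-b)(t)\le\int_0^t\mathcal S_{t-s}\big[\Psi(p)+(\Lambda-\kappa)(p-b)\big]\d s\le2\Lambda\int_0^t\|(p-b)^+(s)\|_\infty\,\d s .
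\]
Gronwall's lemma yields $p\le b$.

It follows that $|S|-e=(\eps^2p^2-G^2)/2\eps\le(3\beta+\beta^2)/2\eps$, that is, $|S|\le\rho$. This also gives $|H|^2\rho\le\mathsf f^2/\eps$. For a.e.\ $t$ the function $u(t)$ is Lipschitz and in ${\sf D}(\Delta)$. Then $\la\nabla u,v\ra\in\W$ for $v\in\testv_c(\X)$, and
\[
\int\mathsf f\la\nabla u,v\ra=-\int\la\nabla e,v\ra+\eps\nabla v(\nabla u,\nabla u)=\int e\div v-S:\nabla v .
\]
The constant added to $e$ does not contribute, because $\int\div v=0$.
\end{proof}

\section{First variation formula and Brakke flow}\label{sec:app}

\subsection{Minimizers}
The plan is to run \eqref{eq:AC} with a forcing term that pins the interface to the boundary of $E$. Minimality forces the dissipation to vanish.

\begin{proof}[Proof of Theorem \ref{thm:min}]
\textbf{Step 1}: \emph{pinning.} Fix an open set $U\Subset\Omega$, a compact set $C\subset U$ and $\tau>0$. Intersect $E$ with an open set of finite perimeter that contains $\overline U$ and is relatively compact in $\Omega$. We may then assume in this step that $E$ is bounded and has finite perimeter. By \eqref{eq:min} and the coarea formula,
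\begin{equation}\label{eq:minf}
\Per(E)\le|D\xi|(\X)+\int_{E\cap U}h^+(1-\xi)-\int_{U\setminus E}h^-\xi
\end{equation}
for every $\xi\in BV$ with $0\le\xi\le1$ and $\xi=\chi_E$ outside $U$.

Let $\hat g_k$ be equal to $h^++\tau$ on $E\cap U$, to $h^--\tau$ on $U\setminus E$, to $k$ on $E\setminus U$, and to $-k$ elsewhere. Choose a bounded Lipschitz $g_k$ such that $\|g_k-\hat g_k\|_1\le1/k$ and $h^--2\tau\le g_k\le h^++2\tau$ on $C$. Set
\[
J_k(u):=\int e_{\eps_k}(u)+g_k(\chi_E-\Phi(u)).
\]
Here $\eps_k$ is chosen so small that $\eps_k(1+\|g_k\|_\infty+\Lip g_k)\le1/k$, and that the datum of Lemma \ref{lem:data} has $J_k\le\Per(E)+1/k$. Let $u_k$ solve \eqref{eq:AC} with this datum and with $g=g_k$. By \eqref{eq:energy},
\[
\frac{\d}{\d t}J_k(u_k)=-\int\eps_k(\partial_tu_k)^2 .
\]

Take any times $t_k\in[0,1]$, and put $\xi_k:=\Phi(u_k(t_k))$ and $e_k:=e_{\eps_k}(u_k(t_k))$. Then
\begin{align*}
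\Per(E)+\tfrac2k\ \ge\ J_k(u_k(t_k))+\tfrac1k\ \ge\ &\int e_k+\int_{E\cap U}h^+(1-\xi_k)-\int_{U\setminus E}h^-\xi_k\\
&+\tau\int_U|\xi_k-\chi_E|+k\int_{\X\setminus U}|\xi_k-\chi_E| .
\end{align*}
Since $e_k\ge|\nabla\xi_k|$, the sequence $(\xi_k)$ is precompact in $L^1$, and its limit points equal $\chi_E$ outside $U$. By lower semicontinuity and \eqref{eq:minf} we conclude that
\[
\xi_k\to\chi_E\text{ in }L^1,\qquad\int e_k\to\Per(E),\qquad J_k(u_k(t_k))\to\Per(E).
\]
The choice $t_k=1$ shows that $\int_0^1\!\int\eps_k(\partial_tu_k)^2\to0$. So we can choose $t_k$ such that Lemma \ref{lem:modica} provides a diffuse varifold at time $t_k$, and $\int\eps_k(\partial_tu_k)^2\to0$ at these times. Note that $\rho_k-e_k\to0$ uniformly, by the choice of $\eps_k$.

\textbf{Step 2}: \emph{passing to the limit.} Let $C$ exhaust $\Omega$ and let $\tau\to0$. A diagonal argument gives diffuse varifolds $V_k$ and functions $\xi_k,g_k$ with the following properties, locally in $\Omega$:
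\[
\rho_k\mm\weak P:=\Per(E,\cdot),\qquad\xi_k\to\chi_E\text{ in }L^1,\qquad|\nabla\xi_k|\le\rho_k,\qquad h^--o(1)\le g_k\le h^++o(1).
\]
Moreover $\int\eps_k(\partial_tu_k)^2\to0$ and $H_k\rho_k=\eps_k\partial_tu_k\nabla u_k-g_k\nabla\xi_k$. Since $\mathsf f_k^2/\eps_k\le2\eps_k(\partial_tu_k)^2+4g_k^2\rho_k$, the sequence is bounded in $\Omega$. With $\nu_k:=-\nabla\xi_k/\rho_k$ we have $|\nu_k|\le1$ and
\[
\delta V_k(v)=\int g_k\la\nu_k,v\ra\rho_k+o(1)\qquad\forall v\in\testv_c(\Omega).
\]
Up to a subsequence, $g_k\rho_k\mm\weak hP$ with $h^-\le h\le h^+$.

Let $v_0\in\testv_c(\Omega)$, and let $\eta\in\test_c(\Omega)$ be non-negative and equal to $1$ on the support of $v$. By Lemma \ref{lem:cpt}-ii) and the Gauss--Green formula,
\[
\int\eta|\nu_k-v_0|^2\rho_k\le\int\eta(1+|v_0|^2)\rho_k-2\int\xi_k\div(\eta v_0)\longrightarrow\int\eta|\nu_E-v_0|^2\,\d P .
\]
The limit is as small as we wish for a suitable $v_0$. By Lemma \ref{lem:cpt}-ii) again, $\int g_k\la v_0,v\ra\rho_k\to\int h\la v_0,v\ra\,\d P$. Hence $\delta V_k(v)\to\int h\la\nu_E,v\ra\,\d P$, which is the claim.
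\end{proof}

\subsection{The flow}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Let $u_\eps$ solve \eqref{eq:AC} with $g=0$ and the data of Lemma \ref{lem:data}. Let $V_\eps(t)$ be the varifold of Lemma \ref{lem:modica}. Now $\mathsf f=\eps\partial_tu_\eps$ and $\rho-e=O(\eps)$. Put $\mathcal E_\eps:=\int e_\eps(u_0^\eps)$. By \eqref{eq:energy},
\begin{equation}\label{eq:diss}
\int e_\eps(u_\eps(t))+\int_0^t\!\!\int\eps(\partial_tu_\eps)^2=\mathcal E_\eps\longrightarrow\Per(E),
\end{equation}
and for $\phi\in\test_c(\X)$
\begin{equation}\label{eq:pre}
\frac{\d}{\d t}\int\phi\,e_\eps(u_\eps)=-\int\phi\,\eps(\partial_tu_\eps)^2-\delta V_\eps(t)(\nabla\phi).
\end{equation}

\textbf{Step 1}: \emph{convergence.} By \eqref{eq:diss} and \eqref{eq:pre}, the functions $t\mapsto\int\phi\,e_\eps(u_\eps)$ have uniformly bounded variation on bounded intervals. By Helly's theorem, along a sequence $\eps\to0$ we have $e_\eps(u_\eps(t))\mm\weak\mu_t$ for every $t\ge0$. The curve $t\mapsto\mu_t$ is weakly continuous outside a countable set, and $\mu_0=\Per(E,\cdot)$.

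The functions $\Phi(u_\eps(t))$ are bounded in $BV_\loc$. By the Cauchy--Schwarz inequality,
\[
\|\Phi(u_\eps(t))-\Phi(u_\eps(s))\|_1\le\sqrt{2|t-s|}\,\mathcal E_\eps .
\]
So, along a further subsequence, they converge in $L^1_\loc$ for every $t$. Since $\int G(u_\eps)^2\to0$, the limit is a characteristic function $\chi_{E_t}$. Item i) follows by lower semicontinuity.

\textbf{Step 2}: \emph{codimension one.} By Fatou's lemma, for a.e.\ $t$ there is a subsequence along which $\int\mathsf f^2/\eps$ is bounded at time $t$. Along it, $V_\eps(t)$ is bounded. We check the hypotheses of Proposition \ref{prop:codim} for $\psi:=G(u_\eps)^2$. Clearly $\psi\le\frac94$, $|\nabla\psi|\le12e$ and $\int\psi\le2\eps\mathcal E_\eps$.

For the remaining hypothesis we argue as in \cite{HT}. Multiply the definition of $\mathsf f$ by $\eta F'(u)$, where $\eta\in\test_c(\X)$ is non-negative:
\[
\int\eta\Big(\eps F''(u)|\nabla u|^2+\frac{F'(u)^2}\eps\Big)=-\int F'(u)\big(\eta\mathsf f+\eps\la\nabla u,\nabla\eta\ra\big)=O(\eps).
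\]
We have $F''=36(1-G)$ and $(F')^2=(36-24G)G^2\ge36(1-G)G^2$. So the left-hand side is at least $72\int\eta(1-G)e$. Since $G^2\ge1-2(1-G)$, we obtain $\int\eta\psi e\ge\int\eta e-O(\eps)$. Hence every weak limit of $\psi\rho\mm$ is at least $\mu_t$. By Proposition \ref{prop:codim}, $\mu_t$ has codimension one and is $(n-1)$-rectifiable on $\X^*$.

\textbf{Step 3}: \emph{the mean curvature.} By \eqref{eq:diss}, the functions $t\mapsto\delta V_\eps(t)(v)$ are bounded in $L^2(0,\infty)$ for each test field $v$. Pass to a subsequence along which they converge weakly to some $\ell_v$, for all $v\in\mathcal D$. We may also assume that the measures $(\int\eps(\partial_tu_\eps)^2\d\mm)\,\d t$ converge weakly to a finite measure $\Theta$.

For $\sigma>0$, let $V_{\eps,\sigma}$ be obtained by averaging $\rho$, $S$ and $H\rho$ over the time interval $(t,t+\sigma)$. By convexity it is a diffuse varifold, and its density $|H|^2\rho$ is at most the average of $\eps(\partial_tu_\eps)^2$.

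Almost every $t$ is a continuity point of $\mu_t$, a Lebesgue point of every $\ell_v$, and a point where $\Theta$ has a finite derivative. For such a $t$, let $\sigma\to0$ and choose $\eps=\eps(\sigma)$ small enough. Then $V_{\eps,\sigma}$ is a bounded sequence, its weights converge to $\mu_t$, and $\delta V_{\eps,\sigma}(v)\to\ell_v(t)$ for $v\in\mathcal D$. By Theorem \ref{thm:main}-i), $\mu_t$ has a mean curvature $H_t$ with
\begin{equation}\label{eq:Ht}
\int\la H_t,v\ra\,\d\mu_t=\ell_v(t)\qquad\forall v\in\mathcal D .
\end{equation}
These identities determine $H_t$. This completes the proof of ii).

\textbf{Step 4}: \emph{Brakke's inequality.} Fix a non-negative $\phi\in\test_c(\X)$. Pass to a further subsequence along which $\ell_{\nabla\phi}$ and $\ell_{\phi v}$, $v\in\mathcal D$, exist as well, and $(\int\phi\,\eps(\partial_tu_\eps)^2\d\mm)\,\d t$ converges weakly to a measure $\Theta_\phi$. Repeat Step 3 with these additional requirements. By \eqref{eq:Ht} we obtain the same $H_t$ for a.e.\ $t$. Theorem \ref{thm:main}-i) now also gives
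\[
\int\la H_t,\nabla\phi\ra\,\d\mu_t=\ell_{\nabla\phi}(t),\qquad\int\phi|H_t|^2\,\d\mu_t\le\frac{\d\Theta_\phi}{\d t}(t)\qquad\text{for a.e.\ }t .
\]
The second integral equals $\sup_{v\in\mathcal D}\big(2\ell_{\phi v}(t)-\int\phi|v|^2\d\mu_t\big)$ for a.e.\ $t$, so it is measurable in $t$. Integrating \eqref{eq:pre} and letting $\eps\to0$, we find
\[
\int\phi\,\d\mu_{t_2}-\int\phi\,\d\mu_{t_1}\le-\Theta_\phi((t_1,t_2))-\int_{t_1}^{t_2}\ell_{\nabla\phi}\,\d t .
\]
This implies \eqref{eq:brakke}.
\end{proof}

\end{document}
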